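\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\dist}{\mathsf d}
\newcommand{\D}{\mathsf D}
\newcommand{\meas}{\mathfrak m}
\newcommand{\haus}{\mathcal H}
\newcommand{\X}{\mathcal X}
\newcommand{\Reg}{\mathcal R}
\newcommand{\Gr}{\mathsf{Gr}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
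\DeclareMathOperator{\essdim}{essdim}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\def\Xint#1{\mathchoice{\XXint\displaystyle\textstyle{#1}}{\XXint\textstyle\scriptstyle{#1}}{\XXint\scriptstyle\scriptscriptstyle{#1}}{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$ }\vcenter{\hbox{$#2#3$ }}\kern-.6\wd0}}
\def\avg{\Xint-}

\title{Covering numbers, Hausdorff dimension and positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in a complete $n$-manifold with $\Ric\ge0$ and $\Sc\ge1$, every ball of radius $R$ can be covered by $C(n)(R/r)^{n-2}$ balls of radius $r$, whenever $1\le r\le R$. No noncollapsing is assumed. Every asymptotic cone of such a manifold has Hausdorff dimension at most $n-2$ and locally finite $(n-2)$-dimensional Hausdorff measure, and harmonic functions of growth order $d$ form a space of dimension at most $C(n)d^{n-3}$. All these exponents are sharp. The main step is to prove that an $\RCD(K,n)$ space of essential dimension at most $n-2$ has Hausdorff dimension at most $n-2$. We also show that having the maximal number of linear growth harmonic functions forces a splitting exactly when $n\le4$.
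\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Gromov \cite{Gro} predicted that an $n$-manifold with uniformly positive scalar curvature looks at most $(n-2)$-dimensional from far away. Under nonnegative Ricci curvature, X.~Zhu \cite{Zhu} tested this prediction on asymptotic cones and on harmonic functions. Let $h_d(M)$ be the dimension of the space of harmonic functions on $M$ of growth order at most $d$. Throughout, $n\ge3$, and manifolds are connected, complete and without boundary.

\begin{theorem}[\cite{Zhu,Ant,Han26}]\label{thm:known}
If $(M,g)$ is an open $n$-manifold with $\Ric_g\ge0$ and $\Sc_g\ge K>0$, then its asymptotic cones have essential dimension at most $n-2$, and $h_1(M)\le n-1$.
\end{theorem}

Building on \cite{WXZZ}, Zhu proved this, together with bounds on the first Betti number, when the volumes of unit balls are bounded below \cite[Theorems 1.3 and 1.6]{Zhu}. That assumption was removed in the course of the recent solution of Gromov's volume growth conjecture
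\begin{equation}\label{eq:volume}
\vol_g(B_R(p))\le C(n)K^{-1}R^{n-2}
\end{equation}
by Antonelli \cite{Ant}, Ge \cite{Ge}, Koirala \cite{Koi} and Kong--Zhu \cite{KZ}; see \cite[Corollary 3.2]{Ant} and \cite[Corollary 3.10]{Han26}.

The essential dimension ignores sets of measure zero, and these may be the largest part of a collapsed space. Pan--Wei \cite{PW} found asymptotic cones of essential dimension $2$ and arbitrarily large Hausdorff dimension. Multiplying their manifolds by $\Sph^2$ gives the same cones under uniformly positive scalar curvature. So the following is not answered by Theorem \ref{thm:known}.

\begin{question}\label{q:main}
Under the hypotheses of Theorem \ref{thm:known}, is the Hausdorff dimension of every asymptotic cone at most $n-2$?
\end{question}

The answer is yes under nonnegative sectional curvature and noncollapsing \cite[Theorem 1.9]{Zhu}. To our knowledge the Ricci case was open, even with noncollapsing. The bound \eqref{eq:volume} does not directly help, since counting disjoint balls requires a matching lower bound on their volumes. We answer Question \ref{q:main} affirmatively, with a uniform covering estimate. For the statements about large scales it is enough to assume
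\begin{equation}\label{eq:decay}
\Ric_g\ge0,\qquad \dist(p,x)^2\,\Sc_g(x)\to\infty\quad\text{as }x\to\infty .
\end{equation}

We begin with harmonic functions. Nonnegative Ricci curvature alone gives $h_d\le C(n)d^{n-1}$, by Colding--Minicozzi \cite{CM}; see also Li \cite{Li}. We show that two dimensions are lost in every degree.

\begin{theorem}\label{thm:harmonic}
If an open $n$-manifold $(M,g)$ satisfies \eqref{eq:decay}, then $h_d(M)\le C(n)d^{n-3}$ for all $d\ge1$.
\end{theorem}

The exponent is attained by $\R^{n-2}\times\Sph^2$. In degree one, \cite[Question 1.5]{Zhu} asks whether this product is the only manifold with $h_1=n-1$, up to diffeomorphism. Even if $\R^{n-2}\times\R P^2$ is allowed, the answer depends on $n$.

\begin{proposition}\label{prop:equality}
If $n\le4$, a manifold as in Theorem \ref{thm:known} with $h_1=n-1$ is isometric to $\R^{n-2}\times\Sigma$, with $\Sigma$ diffeomorphic to $\Sph^2$ or $\R P^2$. For every $n\ge5$, the manifold $\Sph^{n-3}\times\R^3$ has a complete metric with $\Ric>0$, $\inf\Sc>0$, $\inf_x\vol(B_1(x))>0$ and $h_1=n-1$.
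\end{proposition}

These examples do not split, and for $n\ge6$ they are not homotopy equivalent to either product. Theorem \ref{thm:harmonic} will be deduced from our main result on asymptotic cones. We write $\Reg_{n-2}(X)$ for the set of points of $X$ at which every tangent cone is $\R^{n-2}$.

\begin{theorem}\label{thm:cone}
There are $C(n),\eta(n)>0$ such that every asymptotic cone $X$ of an open $n$-manifold satisfying \eqref{eq:decay} has the following properties.
\begin{enumerate}
\item For $0<r\le R$, each ball $B_R(x)\subset X$ is covered by $C(n)(R/r)^{n-2}$ balls of radius $r$. In particular $\dim_{\haus}X\le n-2$ and $\haus^{n-2}(B_R(x))\le C(n)R^{n-2}$.
\item Outside a set of Hausdorff dimension at most $n-2-\eta(n)$, the space $X$ is a countable union of subsets of $\Reg_{n-2}(X)$, each bi-Lipschitz to a subset of $\R^{n-2}$.
\end{enumerate}
\end{theorem}

One cannot replace $\infty$ in \eqref{eq:decay} by a large constant, as a smoothed cone over a small round sphere shows. The covering estimate also holds on the manifold itself, down to the curvature scale.

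\begin{theorem}\label{thm:cover}
Let $(M,g)$ be an $n$-manifold and $0<r\le R$. If $\Ric_g\ge-(n-1)R^{-2}$ on $M$ and $\Sc_g\ge r^{-2}$ on $B_{2R}(p)$, then $B_R(p)$ is covered by $C(n)(R/r)^{n-2}$ balls of radius $r$.
\end{theorem}

Taking $r=K^{-1/2}$ and using Bishop's inequality recovers \eqref{eq:volume}, which is not used in our proof. Behind both theorems is a fact that does not involve scalar curvature.

\begin{theorem}\label{thm:rcd}
Let $X$ be an $\RCD(-(n-1),n)$ space of essential dimension at most $n-2$. Then $X$ satisfies (1) of Theorem \ref{thm:cone} for $R\le1$, and it satisfies (2).
\end{theorem}

Cheeger--Colding \cite{CC} proved that a collapsed Ricci limit space has Hausdorff dimension at most $n-1$, and De Philippis--Gigli \cite{DPG18} extended this to $\RCD$ spaces. Theorem \ref{thm:rcd} is the corresponding statement one dimension lower. Our constants come from compactness arguments and are not effective.

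The main difficulty is to control the points of an $\RCD(0,N)$ space at which some tangent cone contains no line. Gradients of harmonic functions vanish at such points. Suppose that they carry a Frostman measure of dimension close to $N-2$, and let $G$ be a Green function with pole at a maximum point of the potential of this measure. We compare the subharmonic function $|\nabla G|^{(N-2)/(N-1)}$ with the potential and find that $G$ has no flux, which is absurd. This works unless the measure of small balls decays almost like $r^N$, and in that case the space is almost conical at most scales. Both cases are treated in section \ref{sec:nonsplit}. In section \ref{sec:charts} an induction on the number of Euclidean factors turns these dimension bounds into a uniform covering. The theorems are proved in section \ref{sec:proofs}.

Several ingredients are borrowed. The way scalar curvature enters, Lemma \ref{lem:scalar}, is due to Antonelli and Kong--Zhu. The subharmonicity comes from Yau's refined Kato inequality; compare Colding's work on gradients of Green functions \cite{Col}. The vanishing of gradients at singular points was studied by De Philippis--N\'u\~nez-Zimbr\'on \cite{DPNZ}. Proposition \ref{prop:light} uses the quantitative stratification of Cheeger--Naber \cite{CN}, and Lemma \ref{lem:flat} uses a weighted maximal function as in Bru\`e--Naber--Semola \cite{BNS}. Iterating a covering by good sets and bad balls is familiar from Cheeger--Jiang--Naber \cite{CJN}.

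\section{Preliminaries and notations}\label{sec:prelim}

We put $k=n-2$. Balls are open, and $\RCD$ spaces $(X,\dist,\meas)$ have full support. A single point is allowed.

\subsection{Spaces of essential dimension at most $n-2$}

We freely use the Bishop--Gromov and Poincar\'e inequalities. For $x\in X$ and $r>0$ let
\[
X_{x,r}=\big(X,\ r^{-1}\dist,\ \meas(B_r(x))^{-1}\meas,\ x\big).
\]
Pointed $\RCD(-1,n)$ spaces whose unit ball has measure one form a compact set in the pointed measured Gromov--Hausdorff topology. We fix a metric $\D$ inducing this topology.

The essential dimension $\essdim X$ is the integer $\ell$ such that at $\meas$-a.e.\ point every tangent cone is $\R^\ell$ \cite{BS}. It is lower semicontinuous under convergence \cite{Kit}. Hence
\[
\X=\{\text{normalized pointed }\RCD(0,n)\text{ spaces with }\essdim\le k\}
\]
is compact. It is also invariant under $X\mapsto X_{x,r}$.

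An $\RCD(0,N)$ space with $N\ge2$ that contains a line is the metric measure product of $\R$ and an $\RCD(0,N-1)$ space \cite{Gig}. A space other than a point has positive essential dimension. Therefore
\begin{equation}\label{eq:top}
X\in\X\ \text{ and }\ X=\R^k\times Y\quad\Longrightarrow\quad Y\text{ is a point.}
\end{equation}
If $X$ is $\RCD(0,N)$ and $\meas(B_r(x))/r^N$ is independent of $r$, then $X$ is a metric cone with vertex $x$ \cite{DPG16}.

\subsection{Splitting maps}

For a map $u=(u^1,\dots,u^j)$ let $\Gr(u)$ be the matrix $(\langle\nabla u^a,\nabla u^b\rangle)$. Let $(X_i,p_i)$ be normalized $\RCD(-\delta_i,n)$ spaces with $\delta_i\to0$. We use the two directions of the almost splitting theorem; see \cite{BPS,BNS} and \cite[Lemma 2.6]{Zhu}.
\begin{itemize}
\item[(S1)] If $X_i\to\R^j\times Y$, there are $R_i\to\infty$ and harmonic maps $u_i:B_{R_i}(p_i)\to\R^j$ with $|\nabla u_i|\le C(n)$ such that, for each fixed $R$,
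\[
\avg_{B_R(p_i)}\big(|\Gr(u_i)-I|+|\Hess u_i|^2\big)\,d\meas_i\to0 .
\]
\item[(S2)] Suppose $R_i\to\infty$, and $u_i:B_{R_i}(p_i)\to\R^j$ are harmonic with $u_i(p_i)=0$ and $\avg_{B_R(p_i)}|\Gr(u_i)-I|\to0$ for each fixed $R\ge1$. Then, along a subsequence, $X_i\to\R^j\times Y$ and $u_i$ converges locally uniformly to the projection onto $\R^j$.
\end{itemize}

\subsection{Heat kernel and harmonic functions}

Let $Y$ be an $\RCD(0,N)$ space with heat kernel $H_t$ and heat semigroup $P_t$. We have $P_t1=1$ and, by \cite{JLZ},
\begin{equation}\label{eq:gauss}
\frac{e^{-\dist(y,z)^2/3t}}{C\,\meas(B_{\sqrt t}(y))}\le H_t(y,z),\qquad
H_t(y,z)+\sqrt t\,|\nabla H_t(y,\cdot)|(z)\le\frac{C\,e^{-\dist(y,z)^2/5t}}{\meas(B_{\sqrt t}(y))}.
\end{equation}
Each ball $B_r(y)$ has a cutoff function $\psi$, equal to one on it and vanishing outside $B_{2r}(y)$, with $r|\nabla\psi|+r^2|\Delta\psi|\le C$ \cite{MN}. Functions with bounded Laplacian are locally Lipschitz \cite{Jia}.

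Sub- and superharmonic functions are understood in the weak $W^{1,2}_{\rm loc}$ sense. The weak Harnack inequality \cite[Chapter 8]{BB} gives $\gamma,\Lambda,C>0$ such that $(\avg_{B_r(y)}\psi^\gamma)^{1/\gamma}\le C\essinf_{B_r(y)}\psi$ for every superharmonic $\psi\ge0$ on $B_{\Lambda r}(y)$.

If $f$ is harmonic on an open set, then $q=|\nabla f|^2$ is in $W^{1,2}_{\rm loc}$ and $\nabla q=2\Hess f(\nabla f)$. With $\ell=\essdim Y$, the Bochner inequality of \cite{Han18} reads
\begin{equation}\label{eq:bochner}
\tfrac12\Delta q\ge|\Hess f|^2+\frac{(\tr\Hess f)^2}{N-\ell}.
\end{equation}
When $\ell=N$, the trace vanishes and the last term is omitted.

\subsection{Limits with large scalar curvature}

The next lemma is a form of \cite[Proposition 3.1]{Ant} and \cite[Lemma 4.2]{KZ}. We recall their argument.

\begin{lemma}\label{lem:scalar}
Let $(M_i,p_i)$ be $n$-manifolds with $\Ric\ge-(n-1)$ converging, with normalized measures, to $X$. Suppose that $\inf_{B_\rho(q_i)}\Sc\to\infty$ for some $\rho>0$ and some points $q_i$ at bounded distance from $p_i$. Then $\essdim X\le k$.
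\end{lemma}

\begin{proof}
Suppose not, and blow up at a regular point in the limit of the balls $B_\rho(q_i)$. By a diagonal argument we may assume that $M_i\to\R^\ell$ with $\ell\ge n-1$, that $\Ric\ge-\delta_i$ with $\delta_i\to0$, and that $\inf_{B_2(p_i)}\Sc\to\infty$. Take $u=(u^1,\dots,u^{n-1})$ from (S1). Let $\omega=du^1\wedge\dots\wedge du^{n-1}$, and let $\nu$ be the vector field dual to $*\omega$, which is defined up to sign.

The Weitzenb\"ock curvature term of $du^a$ is $\Ric(\nabla u^a,\nabla u^a)$, and that of $\omega$ is $\Ric(\nu,\nu)$. For a compactly supported form $\xi$, the integral of the curvature term equals $\int(|d\xi|^2+|d^*\xi|^2-|\nabla\xi|^2)\le C\int|\nabla\xi|^2$. Apply this to $du^a$ and $\omega$, multiplied by a cutoff. With $T=\Ric+g\ge0$ we obtain
\[
\int_{B_1(p_i)}\Big(T(\nu,\nu)+\sum_aT(\nabla u^a,\nabla u^a)\Big)\le C\vol(B_1(p_i)).
\]
For large $i$ we have $|\Gr(u)-I|\le1/2$ on at least half of $B_1(p_i)$. There $\nabla u^1,\dots,\nabla u^{n-1},\nu$ is a uniformly nondegenerate frame, so the integrand is at least $c\tr T\ge c\,\Sc$. This is a contradiction.
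\end{proof}

\section{Points without line splitting}\label{sec:nonsplit}

We separate points according to how fast the measure of small balls decays.

\begin{definition}
Let $\alpha\in(0,1/2)$. A point $y$ of an $\RCD(0,N)$ space is \emph{$\alpha$-heavy} if $\liminf_{r\to0}r^{\alpha-N}\meas(B_r(y))>0$, and \emph{$\alpha$-light} otherwise. For spaces in $\X$ we take $N=n$.
\end{definition}

The goal of this section is the following pair of estimates.

\begin{proposition}\label{prop:heavy}
Let $Y$ be an $\RCD(0,N)$ space other than a point, with $3\le N\le n$. Let $E$ be the set of $\alpha$-heavy points at which some tangent cone contains no line. Then $\dim_\haus E\le N-2-\alpha/4$.
\end{proposition}

\begin{proposition}\label{prop:light}
There is $\alpha=\alpha(n)\in(0,1/2)$ such that, in every $X\in\X$, the set of $\alpha$-light points has Hausdorff dimension at most $n-5/2$.
\end{proposition}

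Put $\beta=(N-2)/(N-1)\in[1/2,1)$.

\begin{lemma}\label{lem:gradient}
Let $Y$ be as in Proposition \ref{prop:heavy}, let $f$ be harmonic on an open set $\Omega\subset Y$, and let $q=|\nabla f|^2$.
\begin{enumerate}
\item For every $\xi>0$, the function $(q+\xi)^{\beta/2}$ is subharmonic on $\Omega$.
\item If some tangent cone at $y\in\Omega$ contains no line, then $\esssup_{B_r(y)}q\to0$ as $r\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda_1,\dots,\lambda_\ell$ be the eigenvalues of $\Hess f$, with $|\lambda_1|$ the largest. Apply Cauchy--Schwarz to $\lambda_1=\tr\Hess f-\sum_{a>1}\lambda_a$ to get
\[
\lambda_1^2\le(N-1)\Big(\sum_{a>1}\lambda_a^2+\frac{(\tr\Hess f)^2}{N-\ell}\Big).
\]
Since $|\nabla q|^2\le4\lambda_1^2q$, inequality \eqref{eq:bochner} gives
\[
\Delta q\ge\frac{2N}{N-1}\lambda_1^2\ge\Big(1-\frac\beta2\Big)\frac{|\nabla q|^2}{q+\xi}.
\]
Now (1) follows from the chain rule.

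For (2), let $m(r)=\esssup_{B_r(y)}q$ and $m_0=\lim_{r\to0}m(r)$. The function $m(\Lambda r)-q$ is bounded, nonnegative and superharmonic on $B_{\Lambda r}(y)$. Its essential infimum on $B_r(y)$ is $m(\Lambda r)-m(r)$, which tends to zero. By the weak Harnack inequality, $\avg_{B_r(y)}|q-m_0|\to0$. If $m_0>0$, then (S2), applied to rescalings of $f/\sqrt{m_0}$, shows that every tangent cone at $y$ splits a line.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:heavy}]
Put $s=N-2-\alpha/4$ and suppose $\dim_\haus E>s$. The set $E$ is Borel, because the $\D$-distance from $Y_{y,r}$ to the closed set of spaces splitting a line is continuous in $(y,r)$. By Frostman's lemma for analytic sets \cite{How}, there is a nonzero finite measure $\mu$, supported in a compact set $S\subset E$, with
\begin{equation}\label{eq:frostman}
\mu(B_r(y))\le r^s\quad(y\in Y,\ r>0),\qquad
\meas(B_r(y))\ge c\,r^{N-\alpha}\quad(y\in S,\ r\le1).
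\end{equation}
For the second condition we used that $E$ is a countable union of Borel sets on which it holds. After restricting $\mu$ and rescaling, we may assume $S\subset B_1(o)$ and $Y\ne B_{10}(o)$ for some $o\in Y$. In this proof, constants may depend on $Y$ and $\mu$.

\smallskip
\noindent\emph{Step 1: the potential and its maximum point.}
Let $P_t\mu(y)=\int H_t(z,y)\,d\mu(z)$ and $U=\int_0^\infty e^{-t}P_t\mu\,dt$. By \eqref{eq:gauss} and \eqref{eq:frostman}, for $t\le1$,
\[
P_t\mu\le Ct^{(s-N+\alpha)/2}=Ct^{-1+3\alpha/8},
\]
and $P_t\mu\le C$ for $t\ge1$. So $U$ is positive and continuous, and it tends to zero at infinity. On $Y\setminus S$ it is locally Lipschitz and solves $\Delta U=U$. Moreover,
\begin{equation}\label{eq:resolvent}
U=e^{-t}P_tU+\int_0^te^{-\tau}P_\tau\mu\,d\tau .
\end{equation}
Let $U_*=\max U$ and $w=U_*-U$. At a point outside $S$ the integral in \eqref{eq:resolvent} is $o(t)$, so there $U\le e^{-t}U_*+o(t)<U_*$ for small $t$. Thus $w>0$ outside $S$, and $w(x)=0$ at some $x\in S$. Fix this point and write $V(r)=\meas(B_r(x))$. Bishop--Gromov for annuli centered at a point other than $x$ gives $V(r)\le Cr$ for small $r$.

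From \eqref{eq:resolvent} we get
\[
w\le U_*t+P_tw,\qquad P_tw(x)\le\int_0^tP_\tau\mu(x)\,d\tau .
\]
By \eqref{eq:gauss}, $H_{r^2}(y,\cdot)\le CH_{4r^2}(x,\cdot)$ for $y\in B_{4r}(x)$, and $P_\tau\mu(x)\le C\tau^{s/2}/V(\sqrt\tau)$. Hence
\[
\sup_{B_{4r}(x)}w\le Cr^2+C\int_0^{2r}\frac{\rho^{s+1}}{V(\rho)}\,d\rho .
\]
Since $V(\rho)/\rho^{N-\alpha/2}\to\infty$ as $\rho\to0$, we can choose $r_i\in(0,1/i]$ minimizing this ratio on $(0,1/i]$ up to a factor $2$. Then $V(\rho)\ge c(\rho/r_i)^{N-\alpha/2}V(r_i)$ for $\rho\le2r_i$. As $s+1-N+\alpha/2>-1$, it follows that
\begin{equation}\label{eq:w}
\frac{V(r)}{r^2}\sup_{B_{4r}(x)}w\le C\big(V(r)+r^s\big)\qquad\text{for }r=r_i .
\end{equation}

\smallskip
\noindent\emph{Step 2: a Green function with pole $x$.}
Let $G_0\in W^{1,2}_0(B_6(o))$ solve $\Delta G_0=H_1(x,\cdot)$. It is Lipschitz on $B_5(o)$. Put $G=\int_0^1H_t(x,\cdot)\,dt-G_0$. For Lipschitz $\psi$ with compact support in $B_5(o)$,
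\begin{equation}\label{eq:flux}
\int\langle\nabla G,\nabla\psi\rangle\,d\meas=\psi(x).
\end{equation}
In particular $G$ is harmonic on $B_5(o)\setminus\{x\}$. By \eqref{eq:gauss}, at distance $\rho\le1$ from $x$,
\[
|\nabla G|\le C+C\int_0^1\frac{e^{-\rho^2/5\lambda^2}}{V(\lambda)}\,d\lambda
\le C\min\{\rho^{1-N+\alpha},\,V(\rho)^{-1}\}.
\]
The first bound uses \eqref{eq:frostman}. The second uses $V(\lambda)\ge\min\{1,(\lambda/\rho)^N\}V(\rho)$. We have $\beta(1-N+\alpha)+s=\beta\alpha-\alpha/4\ge\alpha/4$. So \eqref{eq:w} gives, along $r=r_i$,
\begin{equation}\label{eq:small}
\frac{V(r)}{r^2}\,\sup_{B_{4r}(x)}w\ \esssup_{B_{4r}(x)\setminus B_{r/2}(x)}|\nabla G|^\beta
\le C\big(V(r)^{1-\beta}+r^{\alpha/4}\big)\longrightarrow0 .
\end{equation}

\smallskip
\noindent\emph{Step 3: comparison.}
On $B_4(o)\setminus B_2(o)$ the function $w$ has a positive lower bound. Choose $A>0$ with $|\nabla G|^\beta\le Aw$ a.e.\ on this annulus. For $\xi>0$ define
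\[
v=\big((|\nabla G|^2+\xi)^{\beta/2}-2\xi^{\beta/2}-Aw\big)^+\quad\text{on }B_4(o)\setminus\{x\}.
\]
Then $0\le v\le|\nabla G|^\beta$, and $v=0$ on the annulus. Extend $v$ by zero outside $B_4(o)$.

Outside $S$ we have $\Delta w=-U\le0$, so $v$ is subharmonic there by Lemma \ref{lem:gradient}(1). By Lemma \ref{lem:gradient}(2), $v$ vanishes near each point of $S\setminus\{x\}$. Thus $v$ is subharmonic on all of $Y\setminus\{x\}$.

Let $\phi$ vanish on $B_r(x)$, equal one outside $B_{2r}(x)$, and satisfy $0\le\phi\le1$ and $r|\nabla\phi|+r^2|\Delta\phi|\le C$. The set $\operatorname{supp}v\setminus B_r(x)$ is compact and disjoint from $S$, so $w$ is Lipschitz near it. We may therefore test $\Delta v\ge0$ with $\phi w$ and $\Delta w=-U$ with $\phi v$. Subtracting gives
\[
\int U\phi v\,d\meas\le\int\langle v\nabla w-w\nabla v,\nabla\phi\rangle\,d\meas
=-\int\big(vw\,\Delta\phi+2w\langle\nabla v,\nabla\phi\rangle\big)\,d\meas .
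\]
Caccioppoli's inequality for $v$ gives
\[
\int_{B_{2r}(x)\setminus B_r(x)}|\nabla v|^2\,d\meas\le Cr^{-2}\int_{B_{4r}(x)\setminus B_{r/2}(x)}v^2\,d\meas .
\]
Hence $\int U\phi v$ is bounded by a constant times the left side of \eqref{eq:small}. Letting $r=r_i\to0$ shows that $v=0$. Letting $\xi\to0$, we conclude that $|\nabla G|^\beta\le Aw$ a.e.\ on $B_4(o)$.

Finally, take $\psi=(1-\dist(x,\cdot)/r)^+$ in \eqref{eq:flux}. Since $w$ is continuous and $w(x)=0$,
\[
1\le\frac{V(r)}r\Big(A\sup_{B_r(x)}w\Big)^{1/\beta}\longrightarrow0\qquad\text{as }r\to0 .
\]
This contradiction proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:light}]
The ratio $\theta(x,r)=\meas(B_r(x))/r^n$ is nonincreasing in $r$. Call $x$ a vertex if it is constant in $r$.

We first show that the vertices of $X\in\X$ lie in an isometric copy of $\R^j$ with $j\le n-3$. Write $X=\R^j\times Y$, where $Y$ contains no line. If $j=k$, then $X=\R^k$ by \eqref{eq:top}, and there are no vertices. Otherwise $j\le n-3$. Let $x\neq x'$ be vertices. Since $X$ is a metric cone about $x$, a segment from $x$ to $x'$ extends beyond $x'$. Since $X$ is also a metric cone about $x'$, this segment lies on a line. The projection of a line to $Y$ is constant, so $x$ and $x'$ lie in the same slice $\R^j\times\{y\}$.

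Consequently there is $C_0=C_0(n)$ such that for each $\rho\in(0,1)$ there is $\tau=\tau(n,\rho)\in(0,1)$ with the following property. For any ball $B_r(p)$ in any $X\in\X$, the set
\[
\{x\in B_r(p):\ \theta(x,\tau r)\le(1+\tau)\,\theta(x,r/\tau)\}
\]
is covered by $C_0\rho^{3-n}$ balls of radius $\rho r$. Indeed, rescale counterexamples with $\tau\to0$ to $r=1$. They subconverge in $\X$, and these sets subconverge to a set of vertices, which is a contradiction. Enlarge $C_0$ so that all of $B_r(p)$ is always covered by $C_0\rho^{-n}$ balls of radius $\rho r$. Fix $\rho$ with $2C_0\le\rho^{-1/4}$, and the corresponding $\tau$.

Call $i\in\{0,\dots,L-1\}$ bad for $x$ if $\theta(x,\tau\rho^i)>(1+\tau)\theta(x,\rho^i/\tau)$. The intervals $[\tau\rho^i,\rho^i/\tau]$ have bounded overlap. So the number of bad indices is at most $C(n)\log\big(\theta(x,\tau\rho^L)/\theta(x,1/\tau)\big)$. If $\alpha(n)$ is small, each point of
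\[
T_L=\{x\in B_1(p):\ \theta(x,\tau\rho^L)\le\rho^{-2\alpha L}\theta(x,1/\tau)\}
\]
therefore has at most $L/12$ bad indices. For each of the at most $2^L$ possible sets of bad indices, refine a covering one scale at a time. This covers $T_L$ by
\[
(2C_0)^L\rho^{-(n-3)L}\rho^{-L/4}\le\rho^{-(n-5/2)L}
\]
balls of radius $\rho^L$. An $\alpha$-light point of $B_1(p)$ belongs to $T_L$ for infinitely many $L$, and the dimension bound follows.
\end{proof}

\section{Covering by almost Euclidean charts}\label{sec:charts}

To treat manifolds and their limits together, we allow a bottom scale $\eps\ge0$.

\begin{definition}
A pointed space $(X,p)$ is \emph{$(\delta,\eps)$-admissible} if it is $\RCD(-\delta,n)$ and $\D(X_{x,r},\X)\le\delta$ for all $x\in B_{10}(p)$ and all positive $r\in[\eps,1]$. Here $0<\delta\le1$ and $0\le\eps\le1$.

A bounded set $F\subset X$ is an \emph{$\eps$-chart} if there is a map $u:F\to\R^k$ with
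\[
\tfrac12\dist(x,y)\le|u(x)-u(y)|\le2\dist(x,y)\qquad\text{whenever }\dist(x,y)\ge\eps .
\]
A \emph{regular chart} is a $0$-chart contained in $\Reg_k(X)$.
\end{definition}

Every space in $\X$ is $(\delta,0)$-admissible for all $\delta$. If $(X,p)$ is $(\delta,\eps)$-admissible, $r\ge\eps$ and $\dist(x,p)+10r\le10$, then $X_{x,r}$ is $(\delta,\eps/r)$-admissible. For $0<\eps\le R$, an $\eps$-chart of diameter at most $R$ is covered by $C(n)(R/\eps)^k$ balls of radius $\eps$. To see this, apply $u$ to a maximal $\eps$-separated subset.

This section is devoted to the following statement.

\begin{theorem}\label{thm:step}
There are $\delta,\eta\in(0,1/2)$ and $L\in\mathbb N$, depending only on $n$, with the following property. If $(X,p)$ is $(\delta,\eps)$-admissible and $\eps\le\delta$, then $B_1(p)$ is covered by at most $L$ $\eps$-charts contained in $B_3(p)$ and countably many balls $B_{r_l}(x_l)$ with
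\[
x_l\in B_3(p),\qquad r_l\ge\eps,\qquad\sum_lr_l^{\,k-\eta}\le2^{-k}.
\]
If $\eps=0$ and $\essdim X\le k$, the charts are regular.
\end{theorem}

We start with balls close to $\R^k$.

\begin{lemma}\label{lem:flat}
For every $\sigma\in(0,1)$ there is $\delta_1(\sigma)>0$ with the following property. If $(X,p)$ is $(\delta_1,\eps)$-admissible and $\D(X_{p,1},\R^k)\le\delta_1$, then $B_1(p)$ is covered by one $\eps$-chart $F\subset B_1(p)$ and countably many balls $B_{r_l}(x_l)$ with $x_l\in B_1(p)$, $r_l\ge\eps$ and $\sum_lr_l^{k-1/2}\le\sigma$. If $\eps=0$ and $\essdim X\le k$, the chart is regular.
\end{lemma}

\begin{proof}
Let $(X_i,p_i)\to\R^k$ be normalized and $(\delta_i,\eps_i)$-admissible, with $\delta_i\to0$. It suffices to prove the conclusion for large $i$. Take $u_i$ from (S1), and choose positive numbers $\kappa_i\to0$ with
\[
\int_{B_{10}(p_i)}\big(|\Gr(u_i)-I|+|\Hess u_i|^2\big)\,d\meas_i\le\kappa_i^2 .
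\]
We drop the index when possible. For $x\in B_1(p)$ put
\[
\Theta(x,t)=t\avg_{B_t(x)}|\Hess u|^2\,d\meas .
\]
Call a positive $r\in[\eps,2]$ \emph{clear at $x$} if $\Theta(x,t)\le\kappa$ for all $t\in[r,2]$. Suppose $r$ is clear at $x$. Since $|\nabla\Gr(u)|\le C|\Hess u|$, the Poincar\'e inequality bounds the mean oscillation of $\Gr(u)$ on $B_t(x)$ by $C(\kappa t)^{1/2}$ for $r\le t\le1$. Summing over dyadic scales gives
\begin{equation}\label{eq:gram}
\avg_{B_t(x)}|\Gr(u)-I|\,d\meas\le C\kappa^{1/2}\qquad(r\le t\le2).
\end{equation}

We claim that for large $i$, whenever $r$ is clear at $x$,
\begin{equation}\label{eq:clear}
\meas(B_{2r}(x))\le2^{k+1/2}\meas(B_r(x)),\qquad
\frac r2\le|u(x)-u(y)|\le2r\ \text{ if }\dist(x,y)=r .
\end{equation}
Suppose this fails at $x_i,r_i$ along a subsequence. The maps $(u_i-u_i(x_i))/r_i$ on $(X_i)_{x_i,r_i}$ satisfy the hypothesis of (S2). This follows from \eqref{eq:gram} if $r_i\to0$, and from (S1) if $r_i$ is bounded below. The limit space belongs to $\X$, by admissibility in the first case and because $X_i\to\R^k$ in the second. By \eqref{eq:top} the limit is $\R^k$ with a multiple of Lebesgue measure, and the limit map is an isometry. So \eqref{eq:clear} holds for large $i$ after all.

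Let $F$ be the set of $x\in B_1(p)$ at which every positive $r\in[\eps,2]$ is clear. It is an $\eps$-chart by \eqref{eq:clear}. For $x\in B_1(p)\setminus F$, choose $s_x\in[\eps,2]$ with $\Theta(x,s_x)>\kappa$, larger than half the supremum of all such radii. All radii in $[2s_x,2]$ are clear at $x$. Iterating \eqref{eq:clear} gives $\meas(B_{s_x}(x))\ge c\,s_x^{k+1/2}$. Therefore
\[
s_x^{k-1/2}\le C\,\frac{\meas(B_{s_x}(x))}{s_x}\le\frac C\kappa\int_{B_{s_x}(x)}|\Hess u|^2\,d\meas .
\]
Vitali's lemma now covers $B_1(p)\setminus F$ by balls of radii $r_l=5s_{x_l}$ with $\sum r_l^{k-1/2}\le C\kappa$. This is at most $\sigma$ for large $i$.

Finally let $\eps=0$, $\essdim X\le k$ and $x\in F$. The dyadic summation gives a matrix $Q$ with $|Q-I|\le C\kappa^{1/2}$ and $\avg_{B_t(x)}|\Gr(u)-Q|\to0$ as $t\to0$. Tangent cones at $x$ belong to $\X$. They split $\R^k$, by (S2) applied to $Q^{-1/2}u$. So $x\in\Reg_k(X)$ by \eqref{eq:top}.
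\end{proof}

Call $Z\in\X$ \emph{tame} if it is covered, up to an $\haus^k$-null set, by countably many regular charts.

\begin{lemma}\label{lem:stable}
Let $(Z,z)\in\X$ be tame and $\sigma\in(0,1)$. There are $\delta,\eta,L$, depending on $Z$ and $\sigma$, such that the conclusion of Theorem \ref{thm:step}, with $\sigma$ in place of $2^{-k}$, holds for every $(\delta,\eps)$-admissible $(X,p)$ with $\eps\le\delta$ and $\D(X_{p,1},Z)\le\delta$.
\end{lemma}

\begin{proof}
We first cover $\overline B_1(z)$ by balls $B_{\rho_a/2}(z_a)$, with $z_a\in\overline B_1(z)$ and $\rho_a\le1/10$, carrying weights $\sigma_a\in(0,1]$ such that
\begin{equation}\label{eq:weights}
\sum_a\sigma_a\rho_a^k<\sigma,\qquad
\D(Z_{z_a,\rho_a},\R^k)<\delta_1(\sigma_a)\ \text{ whenever }\sigma_a<1 .
\end{equation}
Cover the null set by balls of weight one with $\sum\rho_a^k<\sigma/2$.

Next let $F\subset\overline B_1(z)$ be a regular chart with map $u$, and let $\sigma'\in(0,1)$. Each $y\in F$ has a radius $\rho_y\le1/10$ with $\D(Z_{y,\rho_y},\R^k)<\delta_1(\sigma')$. Choose disjoint balls $B_{\rho_y/10}(y)$ such that the balls $B_{\rho_y/2}(y)$ cover $F$. The Euclidean balls $B_{\rho_y/40}(u(y))$ are disjoint and lie in a ball of radius $5$. So $\sum\rho_y^k\le C(n)$, independently of $\sigma'$. Giving weight $\sigma'=2^{-m-1}\sigma/C(n)$ to the balls of the $m$-th chart, $m\ge1$, proves \eqref{eq:weights}.

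Pass to a finite subcover, and choose $\eta\in(0,1/2)$ with $\sum\sigma_a\rho_a^{k-\eta}<\sigma$. Take $\delta$ smaller than all the numbers $\rho_a$ and $\delta_1(\sigma_a)$ that occur. If $\delta$ is small enough, there are points $x_a\in B_2(p)$ such that the balls $B_{\rho_a}(x_a)$ cover $B_1(p)$ and $\D(X_{x_a,\rho_a},\R^k)<\delta_1(\sigma_a)$ whenever $\sigma_a<1$.

Keep the balls of weight one. To each of the others, apply Lemma \ref{lem:flat} in $X_{x_a,\rho_a}$. This replaces it by one $\eps$-chart and by balls of radii $r_l\in[\eps,\rho_a]$ with
\[
\sum_l(r_l/\rho_a)^{k-\eta}\le\sum_l(r_l/\rho_a)^{k-1/2}\le\sigma_a .
\]
Summing over $a$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:tame}
Every $X\in\X$ is tame.
\end{proposition}

\begin{proof}
We show, by downward induction on $j\le k$, that each $X=\R^j\times Y$ in $\X$ is tame. For $j=k$ this is \eqref{eq:top}. Let $j<k$. If $Y$ is a point, then $\haus^k(X)=0$. So assume that $Y$ is an $\RCD(0,N)$ space other than a point, where $N=n-j\ge3$.

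Let $A\subset X$ be the set of points at which every tangent cone splits $\R^{j+1}$. Take $\alpha$ from Proposition \ref{prop:light}, and let $E\subset Y$ be as in Proposition \ref{prop:heavy}. If $(a,y)$ is $\alpha$-heavy in $X$, then $y$ is $\alpha$-heavy in $Y$. Hence each point of $X\setminus A$ is $\alpha$-light or lies in $\R^j\times E$. Since
\[
\dim_\haus(\R^j\times E)\le j+N-2-\alpha/4<k\qquad\text{and}\qquad n-5/2<k,
\]
we obtain $\haus^k(X\setminus A)=0$.

For $W\subset X$, let $\Phi(W)$ be the infimum of $\sum r_l^k$ over all coverings of $W$ by countably many regular charts and countably many balls $B_{r_l}(x_l)$. Then $\Phi$ is an outer measure with $\Phi(X\setminus A)=0$, and $X$ is tame if $\Phi(X)=0$.

The tangent cones at a point $x\in A$ are tame, by induction. Lemma \ref{lem:stable}, applied along any convergent sequence of rescalings at $x$, shows that $\Phi(B_r(x))/r^k\to0$. Thus $A$ is the union of the sets
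\[
A_m=\{x\in A:\ \Phi(B_r(x))\le2^{-k-1}r^k\text{ for all }r\le1/m\}.
\]
Let $W$ be the intersection of $A_m$ with a ball of radius $1/(4m)$. Then $\Phi(W)\le(4m)^{-k}$, so a nearly optimal covering of $W$ has all $r_l\le1/(2m)$. Each of its balls that meets $W$ lies in a ball of radius $2r_l$ centered in $W$, and so has $\Phi$-measure at most $r_l^k/2$. It follows that $\Phi(W)\le\Phi(W)/2$, that is, $\Phi(W)=0$. Countable subadditivity gives $\Phi(X)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
By Proposition \ref{prop:tame}, Lemma \ref{lem:stable} with $\sigma=2^{-k}$ provides $\delta_Z,\eta_Z,L_Z$ for every $Z\in\X$. Cover the compact set $\X$ by finitely many $\D$-balls with centers $Z$ and radii $\delta_Z/2$. Over these centers, take $\delta=\min\delta_Z/2$, $\eta=\min\eta_Z$ and $L=\max L_Z$. If $(X,p)$ is $(\delta,\eps)$-admissible, then $X_{p,1}$ lies within $\delta_Z$ of one of the centers $Z$, and the lemma applies.
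\end{proof}

\section{The two-dimension vanishing estimates}\label{sec:proofs}

From now on $\delta,\eta,L$ are the constants of Theorem \ref{thm:step}. Let $\mathcal N_\eps(W)$ be the least number of balls of radius $\eps$ needed to cover $W$.

\begin{lemma}\label{lem:iterate}
If $(X,p)$ is $(\delta,\eps)$-admissible with $\eps>0$, then $\mathcal N_\eps(B_1(p))\le C(n)\eps^{-k}$.
\end{lemma}

\begin{proof}
Let $A$ be the supremum of $(\eps/r)^k\mathcal N_\eps(B_r(x))$ over all pairs $(x,r)$ with $r\ge\eps$ and $\dist(x,p)+10r\le10$. It is finite by doubling. If $\eps/r>\delta$, the quantity is at most $C(n)$, again by doubling.

Otherwise apply Theorem \ref{thm:step} to $X_{x,r}$. The resulting balls have $\eps\le r_l\le r/2$ and centers in $B_{3r}(x)$, so they are among those defining $A$. Hence
\[
\mathcal N_\eps(B_r(x))\le C(n)L(r/\eps)^k+A\sum_l(r_l/\eps)^k\le\big(C(n)L+A/2\big)(r/\eps)^k .
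\]
So $A\le C(n)L+A/2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rcd}]
If $X_i$ satisfy the hypothesis and $r_i\to0$, then every limit of $(X_i)_{x_i,r_i}$ lies in $\X$. So there is $\rho(n)>0$ such that $X_{x,t}$ is $(\delta,0)$-admissible for all $x\in X$ and $t\le\rho$. Lemma \ref{lem:iterate} and doubling give (1) for $R\le1$.

For (2), apply Theorem \ref{thm:step} with $\eps=0$ to $B_\rho(x)$, then to each of the resulting balls, and so on. After $m$ steps, the part of $B_\rho(x)$ not covered by regular charts is covered by balls with $\sum r_l^{k-\eta}\le2^{-km}\rho^{k-\eta}$. Hence the part that is never covered is $\haus^{k-\eta}$-null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cone}]
Let $X$ be a limit of $M_{p,r_i}$ with $r_i\to\infty$. Choose $q_i$ with $\dist(p,q_i)=2r_i$. By \eqref{eq:decay}, the rescaled scalar curvature tends to infinity uniformly on the rescaled unit balls about $q_i$. So $X\in\X$ by Lemma \ref{lem:scalar}. Now apply Theorem \ref{thm:rcd} to $X$ and to all its rescalings.
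\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Rescale so that $R=1$. There is $\Lambda=\Lambda(n)\ge20$, with $(n-1)\Lambda^{-2}\le\delta$, such that
\[
\D(M_{y,t},\X)\le\delta\qquad\text{for }y\in B_{3/2}(p)\text{ and }\Lambda r\le t\le\Lambda^{-1}.
\]
Indeed, counterexamples with $\Lambda\to\infty$ would subconverge to an $\RCD(0,n)$ space, which lies in $\X$ by Lemma \ref{lem:scalar}.

If $r>\Lambda^{-2}$, the theorem follows from doubling. Otherwise $M_{x,1/\Lambda}$ is $(\delta,\Lambda^2r)$-admissible for every $x\in B_1(p)$. By Lemma \ref{lem:iterate}, $B_{1/\Lambda}(x)$ is covered by $C(n)r^{-k}$ balls of radius $\Lambda r$. The theorem again follows from doubling.
\end{proof}

We turn to harmonic functions. The argument follows the counting method of \cite{CM}, with Theorem \ref{thm:cone} supplying the size of the net.

\begin{proof}[Proof of Theorem \ref{thm:harmonic}]
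Let $\mathcal V$ be an $\ell$-dimensional space of harmonic functions of growth order at most $d$ that vanish at $p$, with $\ell\ge1$. For large $r$, the form $D_r(u,u)=\int_{B_r(p)}|\nabla u|^2$ is positive definite on $\mathcal V$. In a fixed basis, $\Gamma(r)=\log\det D_r$ is nondecreasing, and $\Gamma(r)\le\ell(2d+n)\log r+O(1)$. So there are arbitrarily large $R$ with
\[
\Gamma(2R)-\Gamma(R)\le(n+3)d\,\ell .
\]
Put $m=\lceil d\rceil$ and $b=R/m$. Let $\lambda=\lambda(n)\le1/20$ be a constant chosen below. By Theorem \ref{thm:cone} and Gromov compactness, for large $R$ a maximal $\lambda b$-separated subset of $B_{2R}(p)$ has at most $C(n)(m/\lambda)^k$ points.

Divide $[R,2R]$ into $m$ intervals of length $b$. By averaging, one of them, $[a,a+b]$, satisfies both
\[
\Gamma(a+b)-\Gamma(a)\le2(n+3)\ell,\qquad J\le C(n)\lambda^{-k}m^{k-1},
\]
where $J$ is the number of points of the net in $B_{a+b}(p)\setminus B_a(p)$.

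Consider the $\lambda b$-balls about net points that meet the middle third of this annulus. They cover the middle third, their doubles lie in the annulus, and these doubles have bounded overlap. The functions $u\in\mathcal V$ with zero mean on each of these balls form a subspace of codimension at most $J$. For such $u$, the Caccioppoli and Poincar\'e inequalities give
\[
D_a(u,u)\le\frac{36}{b^2}\int_{B_{a+2b/3}(p)\setminus B_{a+b/3}(p)}u^2\le C_1(n)\lambda^2D_{a+b}(u,u).
\]
All eigenvalues of $D_{a+b}$ relative to $D_a$ are at least $1$, and at least $\ell-J$ of them are at least $(C_1\lambda^2)^{-1}$. Choose $\lambda$ so that $\log(C_1\lambda^2)^{-1}\ge4(n+3)$. Then $4(\ell-J)\le2\ell$, so $\ell\le2J\le C(n)d^{n-3}$. The constants add one more dimension.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:equality}]
If $n\le4$, then $M$ has at most quadratic volume growth by Theorem \ref{thm:cover}, so it is parabolic. For a harmonic function $u$ of linear growth, $|\nabla u|^2$ is bounded and subharmonic, hence constant. Bochner's formula gives $\Hess u=0$. Thus $h_1=n-1$ implies $M=\R^{n-2}\times\Sigma$. The surface $\Sigma$ has curvature at least $K/2$, so it is a sphere or a projective plane.

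For $n\ge5$ we adapt the Riemannian Schwarzschild ansatz; compare the warped product examples of Kasue--Washio \cite{KW}. Put $a=(n-4)/2$ and define $f,h$ by
\[
f''=\tfrac a2f^{-a-1},\qquad f(0)=1,\qquad f'(0)=0,\qquad h=\tfrac2af' .
\]
Then $(f')^2=1-f^{-a}$ and $h'=f^{-a-1}$. The function $f$ is even, $h$ is odd, and $h'(0)=1$. Hence
\[
g=dr^2+f^2g_{\Sph^{n-3}}+h^2g_{\Sph^2}
\]
is a smooth complete metric on $\Sph^{n-3}\times\R^3$. As $r\to\infty$ we have $f/r\to1$ and $h\to2/a$, so unit balls have volume bounded below.

We compute
\[
\frac{f''}f=\frac{f'h'}{fh}=\frac a2f^{-a-2},\qquad\frac{h''}h=-\frac{a(a+1)}2f^{-a-2}.
\]
Using $n-3=2a+1$, the eigenvalue of $\Ric$ in the radial direction and along $\Sph^{n-3}$ is $\frac a2f^{-a-2}$. Along $\Sph^2$ it is
\[
\frac{a^2}4\Big(\frac{1-f^{-2a-2}}{1-f^{-a}}-2f^{-a-2}\Big)\ge\frac{a^2}4\big(1-f^{-a}\big),
\]
and it tends to $a/2$ as $r\to0$. So $\Ric>0$ and $\inf\Sc>0$.

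Let $\omega$ be a coordinate function on $\Sph^{n-3}\subset\R^{n-2}$, and let $J=f^{2a+1}h^2$. The function $\varphi(r)\omega$ is harmonic when
\[
\mathcal L\varphi:=J^{-1}(J\varphi')'-(2a+1)f^{-2}\varphi=0 .
\]
Take the solution that is smooth at $r=0$ with $\varphi(0)=1$. Since $\mathcal Lf=-(1+\frac a2)f^{-a-1}$, the ratio $\psi=\varphi/f$ satisfies
\[
(Jf^2\psi')'=\big(1+\tfrac a2\big)Jf^{-a}\psi .
\]
So $\psi$ is positive and increasing, and $\psi'\le Cr^{-1-a}\psi$ for $r\ge1$. Hence $\psi$ is bounded, and $\varphi\omega$ has linear growth. The $n-2$ coordinate functions and the constants give $h_1\ge n-1$. Equality holds by Theorem \ref{thm:known}.
\end{proof}

\begin{remark}
If $\Ric\ge0$ and $\Sc\ge1$, Theorem \ref{thm:cover} bounds the $(n-1)$-dimensional Hausdorff content of every ball of radius $R\ge1$ by $C(n)R^{n-2}$. This is a small multiple of $R^{n-1}$ when $R=R(n)$ is large. By the theorem of Liokumovich--Lishak--Nabutovsky--Rotman \cite{LLNR}, the Urysohn $(n-2)$-width of $M$ is then at most $C(n)$. This was proved in \cite{Ant} under noncollapsing, and a proof without any Ricci hypothesis is announced in \cite{OAI}. A width bound does not, conversely, control Hausdorff dimension.
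\end{remark}

\end{document}
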